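# Pseudoholomorphic polygons and Szabó homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** The manifold underlying the symplectic Khovanov homology of Seidel and Smith carries an involution, and Floer theory in its fixed locus gives a second link invariant. We prove that this invariant is isomorphic to Szabó's combinatorial deformation of Khovanov homology over $\mathbb Z/2$. More precisely, Szabó's complex is isomorphic to a complex which counts pseudoholomorphic polygons avoiding the anti-diagonal in a symmetric product of a hyperelliptic curve. Counting the remaining polygons gives a spectral sequence from Szabó homology to the Heegaard Floer homology of the branched double cover. This proves one of the two rank inequalities in Szabó's conjecture for all links.

## 1. Introduction

The purpose of this paper is to identify a Floer-theoretic link invariant of Seidel and Smith with a combinatorial invariant of Szabó.

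Symplectic Khovanov homology $Kh_{symp}$ is the Floer cohomology of two Lagrangian products of spheres in a nilpotent slice [SS1]. Rezazadegan [Re] compared its cobordism maps, arc algebras and skein triangle with those of Khovanov homology [Kh]. Abouzaid and Smith [AS] proved that the two theories agree in characteristic zero.

One reason to want a geometric model is that it has symmetries. In [SS2] Seidel and Smith study an involution whose fixed locus is the complement of a divisor $\nabla$, the *anti-diagonal*, in a symmetric product of a curve. Floer cohomology in this locus, with coefficients in $\mathbb F=\mathbb Z/2$, is the *fixed-point symplectic Khovanov homology* $Kh_{symp,inv}$. They construct spectral sequences
$$Kh_{symp}(K)\ \Longrightarrow\ Kh_{symp,inv}(K)\ \Longrightarrow\ \widehat{HF}(\Sigma(K)\#S^1\times S^2),\tag{1}$$
where $\Sigma(K)$ is the branched double cover of the link $K$.

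On the combinatorial side, Szabó [Sz] added explicit higher terms to Khovanov's differential over $\mathbb F$. We write $Sz(K)$ for the homology of the resulting complex. His spectral sequence from Khovanov homology to $Sz(K)$ was conjectured to agree with that of Ozsváth and Szabó [OS3]; see [Se, Conjectures 1.1 and 1.2]. Sarkar, Seed and Szabó [SSS] record the conjecture that it also agrees with the first spectral sequence in (1). We prove that these last two spectral sequences have the same limit.

**Theorem 1.1.** *For every link $K$ there is an isomorphism of relatively $\mathbb Z$-graded vector spaces*
$$Kh_{symp,inv}(K)\cong Sz(K).$$

The proof works at the chain level and keeps track of the polygons which meet $\nabla$. This gives a relation between Szabó's complex and Heegaard Floer theory.

**Theorem 1.2.** *Let $(C(D),d)$ be Szabó's complex for a connected diagram $D$ of $K$, graded so that $d$ has degree one. There are maps $d^{(m)}$ of degree $2m+1$, for $m\geq1$, such that*
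$$d+d^{(1)}+d^{(2)}+\cdots$$
*is a differential with homology $\widehat{HF}(\Sigma(K)\#S^1\times S^2)$. The maps $d^{(m)}$ are supported on those faces of the cube of resolutions whose cobordism has positive genus.*

**Corollary 1.3.** *There is a spectral sequence from $Sz(K)$ to $\widehat{HF}(\Sigma(K)\#S^1\times S^2)$. In particular*
$$\dim Sz(K)\ \geq\ 2\dim\widehat{HF}(\Sigma(K)).$$
*Equality holds exactly when the second spectral sequence in (1) collapses.*

Seidel and Smith conjectured this collapse, and Tweedy [T2] proved it for two-bridge knots. We obtain it for quasi-alternating links (Corollary 5.7). We make no claim that it holds in general, and we do not identify the individual pages of the first spectral sequence in (1).

The proof does not count higher polygons directly. In Section 4 we deform Szabó's complex over a Laurent polynomial ring with one variable for each edge of $D$. Every vertex of the cube then has cohomology in a single degree. A depth estimate shows that such a cube is determined by its one-dimensional faces and its two-dimensional faces of genus one (Theorem 4.4). In Section 5 we build a cube of the same kind from Floer theory, using a local system on one of the Lagrangians, and compute these faces. The uniqueness theorem needs a $\mathbb Z$-grading, and this is what removing $\nabla$ provides.

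The idea of simplifying a cube of resolutions by twisted coefficients comes from work of Baldwin, Ozsváth and Szabó, developed in [BL] and [KK]. Roberts [Ro] gave the analogue for Khovanov homology. The rational function in Lemma 4.3 is the coefficient in the spanning tree complex of [KK]. The terms of our deformation are modelled on Seed's basepoint map [Se]. A model for the Ozsváth–Szabó complex with the rank of Khovanov's chain group was studied by Saltz [Sa].

**Remark 1.4.** Conventions for Floer complexes differ by duality, which here amounts to mirroring $K$. We fix ours in Section 5.3. With the opposite convention, $K$ should be mirrored on one side of Theorem 1.1. Likewise, Szabó defines two mirror versions of his differential, with isomorphic homology. Theorem 1.2 refers to the one chosen in Lemma 4.3.

Sections 2 and 3 review the two invariants. All coefficient rings are $\mathbb F$-algebras.

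## 2. Szabó homology of links

### 2.1. The cube of resolutions

Let $D\subset\mathbb C\subset S^2$ be a connected link diagram with $N\geq1$ crossings, and let $E$ be its set of $2N$ edges. Fix a checkerboard colouring and orient the edges as the boundary of the black regions. Around each crossing the edges point alternately in and out.

For $v\in\{0,1\}^N$ let $D_v$ be the corresponding resolution, $c_v$ its number of circles, and $|v|=\sum v_i$. Each circle is coherently oriented and has black on one side. Identifying a circle with the sum of its edges, we write $\Pi_v\subset\mathbb Z^E$ for the lattice spanned by the circles of $D_v$.

A face $[v,v']$ of dimension $k$ gives a *configuration*, namely the circles of $D_v$ together with $k$ surgery arcs. It also gives a cobordism from $D_v$ to $D_{v'}$ with $k$ saddles. The *genus of the face* is the genus of this cobordism. The cobordism retracts onto the graph $G_{vv'}$ obtained from $D$ by resolving only the crossings at which $v$ and $v'$ agree. If it has $b$ components, then
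$$\operatorname{rank}(\Pi_v\cap\Pi_{v'})=b.\tag{2}$$
The first homology of a planar surface is generated by its boundary, so
$$\Pi_v+\Pi_{v'}=H_1(G_{vv'};\mathbb Z)\quad\text{for faces of genus zero.}\tag{3}$$

A *torus face* is a two-dimensional face of genus one. Equivalently, $k=2$ and $c_v=c_{v'}=b$. Its two arcs lie on opposite sides of one circle and have alternating endpoints, which cut the circle into four segments. Restoring the two crossings turns this circle into a two-component unlink with one component lying over the other. We number the segments cyclically so that $1$ and $3$ form the lower component.

### 2.2. Szabó's differential

Let $V_v=\mathbb F[x_C]/(x_C^2)$, with one variable for each circle $C$ of $D_v$, and put $C(D)=\bigoplus_vV_v$. A monomial in $j$ variables has degree
$$j+\tfrac12(|v|-c_v).$$
Up to a shift, this is the homological degree minus half the quantum degree.

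Orient the surgery arcs arbitrarily. Szabó assigns a linear map $F$ to each oriented configuration, and $d$ is the sum of these maps over all faces. He proves that $d^2=0$ and that the homology $Sz(K)$ is a link invariant. We need only the following parts of his definition [Sz]. A *leaf* is a starting circle which contains exactly one endpoint of an arc.

**(S1)** For a single arc, $F$ is Khovanov's multiplication or comultiplication. In general $F$ has degree one and is natural under orientation-preserving diffeomorphisms of $S^2$. It acts as the identity on circles disjoint from the arcs, and it vanishes if the rest of the configuration is disconnected.

**(S2)** Let $P$ be a point of a starting circle away from the arcs. Then $F$ sends multiples of the variable of the starting circle through $P$ to multiples of the variable of the ending circle through $P$.

**(S3)** If there are at least two arcs and a leaf is joined to a circle $C$, then $F$ kills the multiples of $x_C$. (Of Szabó's five families only type $E$ has leaves, and $C$ is then its central circle.)

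**(S4)** Suppose all arcs point from one circle to distinct leaves lying on the same side of it. Then $F$ sends the product of the leaf variables to the variable of the ending circle.

**(S5)** For a chain of three circles with leaves $C_1,C_3$ we have $F(x_1x_3)=\epsilon x$. For a torus face we have $F(x)=\epsilon x$. In both cases the coefficient $\epsilon\in\mathbb F$ changes when one arc is reversed.

Reversing the orientation of $S^2$ gives a second differential on $C(D)$ with the same properties. It is Szabó's differential for $D$ seen from the other side, which is a diagram of the same link.

## 3. The fixed-point symplectic Khovanov homology of links

### 3.1. Lagrangian tori from matchings

Let $p$ be a polynomial with $2n$ simple roots, and let $\pi:S\to\mathbb C$ be the double cover $y^2=p(z)$. Put $M=\operatorname{Sym}^nS$. The anti-diagonal $\nabla\subset M$ consists of the divisors which contain a whole fibre of $\pi$. For $n\geq2$ we have $\pi_1(M)=H_1(M)=H_1(S)$.

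A *matching* $\alpha$ is a set of $n$ disjoint arcs in $\mathbb C$ joining the roots of $p$ in pairs. Their preimages $\hat\alpha_1,\dots,\hat\alpha_n$ are disjoint circles. The product of these circles is a torus $L_\alpha\subset M\setminus\nabla$, and $H_1(L_\alpha)$ is a subgroup of $H_1(S)$. A pair of matchings $(\alpha,\beta)$ is a bridge diagram of a link, with $\alpha$ on top.

For a finite set of matchings, choose an exact Kähler form on $M$ which is convex at infinity and is a product near the tori [P]. We take its potential to be invariant under the covering involution. This involution reverses each $\hat\alpha_i$, so the tori are exact Lagrangians. The holomorphic form
$$\Omega=\prod_{i<j}(z_i-z_j)\ \bigwedge_i\frac{dz_i}{y_i}$$
has a simple zero along $\nabla$ and no other zeros. The tori admit gradings with respect to $\Omega$; see [Ma], [SS2], [T1].

### 3.2. The Fukaya category

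Form the Fukaya category of these tori as in [Sei], using perturbation data which are trivial near $\nabla$ and near infinity. Every polygon $u$ then satisfies $u\cdot\nabla\geq0$, and we count it with weight $t^{u\cdot\nabla}$. For a Whitney disc with input $\mathbf y$ and output $\mathbf y'$ we have
$$|\mathbf y'|-|\mathbf y|=\operatorname{ind}(u)+2\,u\cdot\nabla,\tag{4}$$
and there is a similar formula for polygons. We obtain a graded $A_\infty$ category $\mathcal F$ over $\mathbb F[t]$ with $|t|=-2$. Its morphism complexes are denoted by $CF$, and a subscript $0$ or $1$ denotes specialization of $t$.

For a bridge diagram $(\alpha,\beta)$ of $K$,
$$HF_0(L_\alpha,L_\beta)=Kh_{symp,inv}(K),\qquad HF_1(L_\alpha,L_\beta)\cong\widehat{HF}(\Sigma(K)\#S^1\times S^2),\tag{5}$$
and the filtration by powers of $t$ gives the second spectral sequence in (1). This description is due to Seidel and Smith [SS2, Section 4]. For independence of the bridge diagram see also [T1] and [HLS]. We will compute the first group, with its relative grading, from the bridge diagram in Section 5.3.

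Let $R=\mathbb F[H_1(L_\alpha;\mathbb Z)]$, and let $\widetilde L_\alpha$ denote $L_\alpha$ with its tautological rank one local system over $R$. Weighting polygons by their holonomy makes $CF(\widetilde L_\alpha,-)$ an $A_\infty$ functor from $\mathcal F$ to complexes of free $R[t]$-modules. For a lattice $\Pi\subset H_1(L_\alpha)$ put $R_\Pi=\mathbb F[H_1(L_\alpha)/\Pi]$.

### 3.3. Input from Heegaard Floer theory

A *skein triple* consists of three matchings which agree outside a disc $\Delta$. The disc contains two arcs of each matching and misses the others, and these six arcs form a planar embedding of the complete graph on four vertices.

We use three standard facts, all at $t=1$. In the first two, $(\alpha,\beta)$ is a diagram of the $c$-component unlink, so that the three-manifold in (5) is $\#^cS^1\times S^2$; see [OS1], [OS2].

**(H1)** The group $HF_1(L_\alpha,L_\beta)$ is supported in the torsion $\mathrm{Spin}^c$ structure. In the relative Maslov grading it is $H^*(T^c)$. Its lowest class $\Theta$ generates it as a module over $HF_1(L_\alpha,L_\alpha)=H^*(T^n)$.

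**(H2)** Let $\Pi=H_1(L_\alpha)\cap H_1(L_\beta)$, the lattice of periodic domains. Floer cohomology with totally twisted coefficients in $\mathbb F[\Pi]$ is the trivial module $\mathbb F$. Hence $HF_1(\widetilde L_\alpha,L_\beta)\cong R_\Pi$.

**(H3)** In one of their two cyclic orders, the tori of a skein triple form an exact triangle whose maps are the classes $\Theta$.

Fact (H3) is the polygon computation in the proof of the surgery triangle [OS3, Theorem 4.5]. Indeed, $\pi^{-1}(\Delta)$ is a twice-punctured torus. A handleslide replaces one curve of each matching by the same boundary component. The three remaining curves lie in a once-punctured torus and meet pairwise once.

## 4. Generalization of Szabó's complex to local coefficients

### 4.1. The twisted complex

Let $R=\mathbb F[\mathbb Z^E]=\mathbb F[w_e^{\pm1}:e\in E]$, placed in degree zero. For a circle or segment $C$ put $w_C=\prod_{e\subset C}w_e$. Set
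$$R_v=R/(w_C+1:C\text{ a circle of }D_v)=\mathbb F[\mathbb Z^E/\Pi_v],\qquad \delta_v=\tfrac12(|v|+c_v).$$
Each $R_v$ is a Laurent polynomial ring.

Next to each edge $e$, on its black side, draw a small circle $o_e$ and an arc pointing from $e$ to $o_e$. We call this a *whisker*. Given a face $[v,v']$ and a subset $W\subset E$, add the whiskers of $W$ to the configuration of the face and define
$$F^W_{v'v}:V_v\to V_{v'},\qquad F^W_{v'v}(a)=F\Big(a\prod_{e\in W}x_{o_e}\Big).$$
We allow $v=v'$ and put $F^\emptyset_{vv}=0$. On $\widetilde C(D)=C(D)\otimes R$ consider the degree one map
$$\partial=\sum_{v\leq v'}\ \sum_{W\subset E}\ \prod_{e\in W}(w_e+1)\cdot F^W_{v'v}.$$
Setting all $w_e=1$ recovers $d$. We write $x_e$ for the variable of the circle through $e$.

**Lemma 4.1.** *If $e\in W$, then $F^W_{v'v}$ kills the multiples of $x_e$ and takes values in the multiples of $x_e$.*

*Proof.* If the whisker at $e$ supplies the only arc, the map is multiplication by $x_e$. Otherwise the first claim is (S3). The second is (S2) applied to a point of $o_e$. ∎

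**Proposition 4.2.** *We have $\partial^2=0$. The component of $\partial$ at a vertex is multiplication by $\sum_C(w_C+1)x_C$. Its cohomology is $R_v$, generated in degree $\delta_v$ by $\prod_Cx_C$.*

*Proof.* Expand $\partial^2$ as a sum of composites $F^{W'}_{v''v'}F^W_{v'v}$. By Lemma 4.1 those with $W\cap W'\neq\emptyset$ vanish. Group the others according to $v$, $v''$ and $U=W\sqcup W'$. The terms of one group have the same coefficient.

Let $D^+$ be $D$ with a kink on each edge, chosen so that the $0$-resolution of the kink is the whisker. The data $v,v'',U$ specify a face of the cube of $D^+$. By (S1), the sum of the composites in the group is the component of $d^2$ on that face, with all whisker circles labelled by their variables. It therefore vanishes.

The map $F^W_{vv}$ is zero unless $W$ is a nonempty set of edges of a single circle $C$. In that case it is multiplication by $x_C$, by (S4) and Lemma 4.1. The sum of $\prod_{e\in W}(w_e+1)$ over such sets is $w_C+1$. Thus the vertex is the Koszul complex of the regular sequence $(w_C+1)_C$. ∎

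### 4.2. Invariants of small faces

A *cube over $R$* is a complex $C=\bigoplus_vC_v$ of finitely generated free graded $R$-modules whose differential has components $C_v\to C_{v'}$ only for $v\leq v'$. Every face has a total complex. We call the cube *based* if $H(C_v)$ is concentrated in degree $\delta_v$ and is free over $R_v$ on a chosen generator $\mathbf e_v$. By Proposition 4.2, $\widetilde C(D)$ is a based cube.

Consider a one-dimensional face $[v,v']$ of a based cube. Write $R_-$ for the ring at the end with fewer circles and $R_+$ for the other. Then $R_+=R_-/(A+1)$, where $A=w_C$ for one of the two circles being merged or created. We define an invariant $\nu\in R_+$.

* For a split, the map on cohomology sends $\mathbf e_v$ to $\nu\,\mathbf e_{v'}$.
* For a merge, $\delta_v=\delta_{v'}$, and the total cohomology $H$ is an extension $0\to R_-\to H\to R_+\to0$. Lift $\mathbf e_v$ to $\tilde{\mathbf e}\in H$ and write $(A+1)\tilde{\mathbf e}=\nu\,\mathbf e_{v'}$. The class of $\nu$ in $R_+$ does not depend on the lift.

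The invariant $\nu$ determines the map $C_v\to C_{v'}$ up to homotopy. In the first case its homotopy class lies in $\operatorname{Hom}_R(R_-,R_+)=R_+$. In the second it lies in $\operatorname{Ext}^1_R(R_+,R_-)$. This group is identified with $R_+$ by applying $\operatorname{Hom}_R(R_+,-)$ to $0\to R_-\xrightarrow{A+1}R_-\to R_+\to0$.

Now consider a torus face. Let $w_1,\dots,w_4$ be the weights of its segments, and put
$$A=w_1w_2,\qquad B=w_2w_3,\qquad R_v'=R_v[(A+1)^{-1},(B+1)^{-1}].$$
Here $R_v=R_{v'}$ and $w_1w_2w_3w_4=1$ in this ring. The monomials $A,B$ are part of a basis of $\mathbb Z^E/\Pi_v$. After inverting $A+1$ and $B+1$, the two middle vertices become acyclic. There is then a connecting map $\mathbf e_v\mapsto\phi\,\mathbf e_{v'}$, and this defines $\phi\in R'_v$.

**Lemma 4.3.** *For $\widetilde C(D)$ we have $\nu=1$ on every one-dimensional face. For one of the two versions of Szabó's differential we also have, on every torus face,*
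$$\phi=\frac1{A+1}+\frac1{B+1}=\frac{A+B}{(A+1)(B+1)}.\tag{6}$$

*Proof.* We suppress the circles disjoint from the surgery arcs. For a split, Lemma 4.1 shows that whiskers do not contribute to the image of $x$. Thus $x\mapsto x_1x_2$ and $\nu=1$.

Consider a merge of circles $C_1,C_2$ with weights $A,A'$. By degree and Lemma 4.1 it has the form
$$1\mapsto1,\qquad x_1\mapsto q_1x,\qquad x_2\mapsto q_2x,\qquad x_1x_2\mapsto0.$$
Here $q_1$ involves only the edges of $C_2$, and $q_2$ only those of $C_1$. The equation $\partial^2(1)=0$ reads $q_1(A+1)+q_2(A'+1)=AA'+1$, that is,
$$\frac{q_1+1}{A'+1}=\frac{q_2+A}{A+1}.$$
The two sides involve disjoint sets of variables, so they are constant. Hence $q_2=1+\epsilon(A+1)$ with $\epsilon\in\mathbb F$. The terms with one whisker show that $\epsilon$ is the coefficient in (S5) for the chain formed by a whisker, $C_1$ and $C_2$. On this face $\partial x_2=(A+1)x_1x_2+q_2x$, and so $\nu=q_2=1$ in $R_+$.

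On a torus face, the path through the vertex with a circle of weight $A$ contributes $q_2/(A+1)=1/(A+1)+\epsilon_1$ to $\phi$. The other path contributes $1/(B+1)+\epsilon_2$. The diagonal contributes the coefficient $\epsilon_3$ of (S5), with no whisker terms by Lemma 4.1.

Reversing a surgery arc changes $\epsilon_3$ and exactly one of $\epsilon_1,\epsilon_2$. Thus $\epsilon_1+\epsilon_2+\epsilon_3$ does not depend on the orientations of the arcs. Up to orientation-preserving diffeomorphism there is only one coloured torus configuration, and such diffeomorphisms preserve the lower component. The sum is therefore a universal constant.

Viewing $D$ from the other side exchanges the upper and lower components. This replaces $(A,B)$ by $(B,A^{-1})$, which adds $1$ to the expression in (6). So the constant vanishes for one of the two versions. ∎

From now on we use this version.

### 4.3. Uniqueness of the twisted complex

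**Theorem 4.4.** *Let $C$ be a based cube over $R$. Suppose that $\nu=1$ on every one-dimensional face, and that $\phi$ generates the ideal $(A+B)\subset R'_v$ on every torus face. Then there is a degree zero chain map*
$$g=\sum_{v\leq v'}g_{v'v}:C\to\widetilde C(D)$$
*such that every $g_{vv}$ is a homotopy equivalence.*

*Proof.* Choose homotopy equivalences $g_{vv}$ which match the generators. We construct $g_{v'v}$ by induction on the dimension $k$ of the face.

Suppose the chain map equation holds on all proper subfaces of $[v,v']$. The terms of the equation on $[v,v']$ which do not involve $g_{v'v}$ form a degree one cocycle in $\operatorname{Hom}_R(C_v,\widetilde C(D)_{v'})$. We can solve for $g_{v'v}$ if and only if its class
$$o\in\operatorname{Ext}^i_R(R_v,R_{v'}),\qquad i=1+\delta_v-\delta_{v'}=1-\tfrac12(k+c_{v'}-c_v),$$
vanishes. For $k=1$ it does, because the invariants $\nu$ agree.

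By (2), the intersection of $\operatorname{Spec}R_v$ with $\operatorname{Spec}R_{v'}$ has codimension $c_v-b$ in the latter. The ring $R_{v'}$ is Cohen–Macaulay, so the Ext group vanishes for $i<c_v-b$ [Mat, Theorems 16.6 and 17.4]. This inequality is equivalent to
$$k+(c_v-b)+(c_{v'}-b)>2.$$
Since $c_v,c_{v'}\geq b$, it holds for all $k\geq3$. It also holds for $k=2$, except on torus faces.

On a torus face $i=0$, so $o\in R_v$. Let $\phi$ be the invariant of $C$ and $\phi_0$ the function (6). After localizing, extend a representative of $\mathbf e_v$ over the two middle vertices so that its differential lies in $C_{v'}$. Applying the partially defined map $g$ to this cochain gives
$$o=\phi+\phi_0.$$

The elements $A+1$, $B+1$ and $A+B$ are distinct primes of $R_v$. By hypothesis, $\phi=m(A+1)^r(B+1)^s\phi_0$ for a monomial $m$ and integers $r,s$. The function $\phi_0$ has simple poles along $A=1$ and $B=1$, whereas $o$ has no poles. Therefore $r=s=0$, and $m$ is congruent to $1$ modulo both $A+1$ and $B+1$. So $m$ is both a power of $A$ and a power of $B$. It follows that $m=1$ and $o=0$. ∎

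## 5. Results on fixed-point symplectic Khovanov homology

### 5.1. Vanishing of the anti-diagonal terms for flat pairs

A pair of matchings is *flat* if its union consists of disjoint embedded circles. We allow common arcs, which are understood to be perturbed into thin bigons.

**Lemma 5.1.** *Let $(\alpha,\beta)$ be a flat pair with $c$ circles. Any two generators are joined by a Whitney disc, and every Whitney disc has $u\cdot\nabla=0$. In particular $HF(L_\alpha,L_\beta)\cong H^*(T^c)[t]$ up to a shift.*

*Proof.* A generator consists of every other branch point on each circle, so there are $2^c$ of them. By (H1) the untwisted differential vanishes and all generators lie in one $\mathrm{Spin}^c$ class. Their Maslov gradings fill an interval of length $c$. By (4) it suffices to show that degree and Maslov grading differ by a constant.

We first show that two generators which differ on a single circle $C$ have degrees differing by one. If $C$ is the only circle, a lift of its interior is an embedded polygon of index one. The corresponding Whitney disc misses $\nabla$, so the claim follows from (4).

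In general, join the two generators by a path in $L_\alpha$ and a path in $L_\beta$, moving only the points over $C$. Together these points travel once around $C$. Write $p=p_Cp'$, where $p_C$ has the roots lying on $C$. The circle encloses an even number of roots of $p'$. A branch of $\sqrt{p'}$ therefore identifies $S$, near $C$, with the curve $y^2=p_C(z)$. Along our loop, $\Omega$ differs from the form for $C$ alone by a constant and by one factor
$$\frac{\prod_j(z-z_j)}{\sqrt{p'(z)}}$$
for each moving point $z$. The product is over the stationary points. Inside $C$ there are twice as many roots of $p'$ as stationary points, so this function has winding number zero on $C$. The degree difference is thus unchanged. Consequently all degrees lie in an interval of length $c$.

Now consider $CF_1(\widetilde L_\alpha,L_\beta)$. Its matrix entries lie in the augmentation ideal of $R$, so it has nonzero cohomology in the top Maslov grading. By (H2) it is a free resolution of $R_\Pi$. This ring is a complete intersection of codimension $c$, so the dual complex is also a resolution.

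A generator below the top grading has nonzero differential. Otherwise it would be a boundary, which is impossible since the entries lie in the augmentation ideal. Dually, a generator above the bottom grading occurs in the differential of another generator. Hence every generator lies on a chain $\mathbf y_0,\dots,\mathbf y_c$ whose consecutive terms are joined by holomorphic strips of index one.

By (4) and positivity, each step raises the degree by at least one. Since the degrees lie in an interval of length $c$, the generator $\mathbf y_j$ lies exactly $j$ above the lowest degree. ∎

For a flat pair we keep the notation $\Theta$ for the generator corresponding to $1\in H^0(T^c)$. As $HF$ is free over $\mathbb F[t]$, a homogeneous class is determined by its degree and its value at $t=1$. In particular $HF^0(L,L)$ is isomorphic as a ring to the even part of $HF_1(L,L)$.

### 5.2. The skein exact triangle

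**Proposition 5.2.** *The triangle of (H3) is exact in $\mathcal F$.*

*Proof.* Any two matchings of a skein triple form a flat pair with $n-1$ circles. By Lemma 5.1 and Poincaré duality, the classes $\Theta$ in the two directions have degrees adding up to $1$. We first compute the sum of the degrees of the three classes $\Theta$ in each cyclic order.

Let $Q$ be a bounded face of the complete graph, and let $z_0$ be the vertex not on $Q$. Order the tori cyclically so that a lift of $Q$ is a positively oriented triangle. In the punctured torus $\pi^{-1}(\Delta)$, the six curves can be drawn as straight lines, with one slope for each matching. After a small displacement, the three curves through $z_0$ therefore bound a small triangle of the same orientation. On each of the $n-2$ common circles take the usual small triangle, with two corners of lower degree and one of higher degree.

The product of these $n$ triangles has index zero. It misses $\nabla$, because the factors have disjoint projections to $\mathbb C$. Hence its three corners, regarded as morphisms in the chosen cyclic order, have degrees adding up to $n$.

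Each pair of matchings bounds a quadrilateral in $\Delta$, whose lifts run from the lower to the higher generator. At its two outer vertices, $Q$ lies inside the corresponding quadrilateral, so these corners are lower generators. At the inner vertex of the graph it lies outside, so this corner is the higher generator. The three classes $\Theta$ therefore have total degree $n-1-(n-2)=1$. In the opposite cyclic order their total degree is $2$.

All morphism groups between the three tori are free over $\mathbb F[t]$, so we may pass to a minimal model. Let $f_1,f_2,f_3$ be the classes $\Theta$ in the order of (H3). Consecutive products are homogeneous and vanish at $t=1$, hence vanish.

At $t=1$, each cyclic triple product $\mu^3(f_{i+2},f_{i+1},f_i)$ equals the identity modulo composites through the other two tori. Such composites lie in the radical of the local ring $H^*(T^n)$. Indeed, one torus cannot be a retract of another, because their Floer cohomology has rank only $2^{n-1}$. So the triple products are invertible at $t=1$.

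In particular they have even degree. This forces $|f_1|+|f_2|+|f_3|=1$, so they have degree zero and are invertible over $\mathbb F[t]$. The triangle detection lemma [OS3, Lemma 4.2], applied to the Yoneda modules, shows that the triangle is exact. ∎

### 5.3. A cube of Lagrangians

We now attach a bridge diagram to $D$, with $n=2N$. Around the $i$th crossing choose a small disc $\Delta_i$. Inside it, place four branch points at the corners of a square, one on each half-edge. The matching $\alpha$ consists of the edges of $D$, shortened so as to end at these points.

For $v\in\{0,1,\infty\}^N$ define $\beta_v$ inside $\Delta_i$ as follows. If $v_i$ is $0$ or $1$, take the two sides of the square which give that resolution. If $v_i=\infty$, take the diagonal along the over-strand. Join the other two corners by an arc which passes outside the square around one end of this diagonal, crossing $\alpha$ once. Then $(\alpha,\beta_v)$ presents the partial resolution $D_v$. Write $L_v=L_{\beta_v}$.

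The three choices at a crossing form a skein triple. The cyclic order in Proposition 5.2 is the same at all crossings, and it is reversed on passing to the opposite category. We use the convention in which it is $0\to1\to\infty$.

The cover $\pi$ is trivial over $\mathbb C\setminus\alpha$. Orient the curves $\hat\alpha_e$ as the boundary of one sheet. This identifies $H_1(L_\alpha)$ with $\mathbb Z^E$, and so identifies the two rings we have called $R$.

**Lemma 5.3.** *A class $\sum n_e\hat\alpha_e$ lies in $H_1(L_v)$ if and only if the numbers $n_e$ agree across each resolving arc and each over-strand, and*
$$n_e+n_{e'}=2n_{e''}$$
*whenever $e,e'$ pass under $e''$. In particular $H_1(L_\alpha)\cap H_1(L_v)=\Pi_v$ for $v\in\{0,1\}^N$.*

*Proof.* The curves $\hat\beta_v$ cut $S$ into two planar pieces, each with one puncture. Hence $H_1(L_v)$ is its own orthogonal complement for the intersection form.

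A curve changes sheet each time it crosses $\hat\alpha$, so its intersections with $\hat\alpha$ alternate in sign. The lift of an arc from $e$ to $e'$ therefore pairs with our class to give $\pm(n_e-n_{e'})$ if the arc has interior disjoint from $\alpha$. It gives $\pm(n_e+n_{e'}-2n_{e''})$ if the arc crosses $e''$ once. ∎

Let $\mathbf x\in M$ be the sum of the heads of the arcs of $\alpha$, for the orientation of Section 2.1. It occupies two opposite corners of every square. It therefore lies on $L_\alpha$ and on every $L_v$ with $v\in\{0,1\}^N$. Any two of these tori come from a flat pair.

By Lemma 5.1 we can join each generator of $(L_\alpha,L_v)$ to $\mathbf x$ by a Whitney disc. We use the boundary of this disc on $L_\alpha$ to trivialize the local system at the generator.

**Lemma 5.4.** *Let $v_0,\dots,v_j\in\{0,1\}^N$ be a sequence along which each coordinate changes at most once.*

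*(a) Every Whitney polygon with boundary on $L_{v_0},\dots,L_{v_j}$ has $u\cdot\nabla=0$.*

*(b) Suppose the sequence is increasing and $[v_0,v_j]$ has genus zero. Then every Whitney polygon with boundary on $L_\alpha,L_{v_0},\dots,L_{v_j}$ has $u\cdot\nabla=0$, and its holonomy lies in $\Pi_{v_0}+\Pi_{v_j}$.*

*Proof.* By Lemma 5.1, attaching a Whitney disc at a corner does not change $u\cdot\nabla$. We may therefore move all corners to $\mathbf x$. The sides become loops, with classes $b_l\in H_1(L_{v_l})$ and, in case (b), $a\in H_1(L_\alpha)$. The sum of these classes is zero.

Since $\pi_1(M)$ is abelian, a class common to two consecutive tori is the boundary class of a Whitney disc from $\mathbf x$ to itself. Attaching that disc transfers the class from one side of the polygon to the next. If we can make all sides trivial in this way, we are left with a sphere. A sphere is a Whitney disc with constant boundary, so it has zero intersection with $\nabla$.

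(a) The map $\bigoplus_iH_1(\pi^{-1}\Delta_i)\to H_1(S)$ is injective, because every component of the complement is noncompact. In each summand the torus changes at most once. It follows that $b_0+\dots+b_l\in H_1(L_{v_l})\cap H_1(L_{v_{l+1}})$ for $l<j$. So we can make the sides trivial one after another.

(b) The class $a$ lies in $H_1(L_{v_0})+H_1(L_{v_j})$. It therefore pairs trivially with $H_1(L_{v_0})\cap H_1(L_{v_j})$. This intersection contains the lifts of the common arcs and the lifts of the circles $\partial\Delta_i$. The former show that the coefficients of $a$ agree across resolved crossings. The latter show that their alternating sum vanishes at every crossing.

Thus $a$ is a cycle on $G_{v_0v_j}$, and by (3) it lies in $\Pi_{v_0}+\Pi_{v_j}$. We can transfer it to the two adjacent sides, and then (a) applies. ∎

For a face $[v,v']$, let $L_{[v,v']}$ be the torus whose index agrees with $v$ in the constant coordinates and is $\infty$ in the others. The next result is a version over $\mathbb F[t]$ of the link surgeries construction of [OS3].

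**Proposition 5.5.** *There is a twisted complex*
$$X=\Big(\bigoplus_{v\in\{0,1\}^N}L_v,\ \sum_{v<v'}f_{v'v}\Big)$$
*over $\mathcal F$, with the $f_{v'v}$ independent of $t$, whose restriction to each face $[v,v']$ is quasi-isomorphic to a shift of $L_{[v,v']}$.*

*Proof.* Write $\Theta_{v'v}\in HF(L_v,L_{v'})$ for the distinguished generator. If the crossings changed from $v$ to $v'$ are disjoint from those changed from $v'$ to $v''$, then
$$\Theta_{v''v'}\,\Theta_{v'v}=\Theta_{v''v}.\tag{7}$$
Indeed, the triangles have multiplicity zero outside the surfaces $\pi^{-1}\Delta_i$, so they lie in $\prod_i\operatorname{Sym}^2(\pi^{-1}\Delta_i)$. In each factor one of the two classes is the unit. The Künneth formula gives (7) at $t=1$, and by Lemma 5.4(a) no power of $t$ occurs.

Grade the tori so that $|\Theta_{v0}|=|v|$. By (7), changing one coordinate from $0$ to $1$ has degree one. By duality the reverse change has degree zero. Using (7) again,
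$$|\Theta_{v'v}|=\#\{i:v_i=0,\ v'_i=1\}\qquad\text{for all }v,v'.\tag{8}$$

By Lemma 5.4(a) the Maurer–Cartan equation does not involve $t$, so we solve it at $t=0$. On one-dimensional faces let $f_{v'v}$ represent $\Theta_{v'v}$. The obstruction on a face of dimension $k$ lies in $HF_0^2(L_v,L_{v'})$. For $k=2$ it is the sum of two products, which are equal by (7). For $k\geq3$ the group vanishes by (8).

We identify the faces by induction on their dimension. A face is the cone of a degree one morphism $\psi:X_0\to X_1$ between two opposite subfaces. By induction these are quasi-isomorphic to tori $L^0,L^1$ which differ at one crossing.

At $t=0$, filter $\hom(X_0,X_1)$ by $|v'|-|v|$. By (8), the graded pieces have cohomology only in degrees at least one. The leading term of $\psi$ is a nonzero class of degree one. Hence $[\psi]$ is nonzero at $t=0$ and lies in the lowest degree of $HF_0(L^0,L^1)$. This means that $[\psi]\equiv\Theta$ modulo $t$.

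By (H1), at $t=1$ we have $[\psi]=\Theta\,a$ for some even $a\in H^*(T^n)$. Lift $a$ to $HF^0(L^0,L^0)$. The equation then holds over $\mathbb F[t]$ by homogeneity. Reducing modulo $t$ shows that $a$ has constant term $1$, so it is invertible. Thus the cone of $\psi$ is isomorphic to the cone of $\Theta$, which Proposition 5.2 identifies with the required torus. ∎

### 5.4. Comparison with Szabó's complex

Put
$$\mathcal C=CF(\widetilde L_\alpha,X)=\bigoplus_{v\in\{0,1\}^N}CF(\widetilde L_\alpha,L_v).$$
Its differential counts polygons with boundary on $L_\alpha,L_{v_0},\dots,L_{v_j}$, for $v_0<\dots<v_j$.

**Theorem 5.6.** *After an overall shift, $\mathcal C|_{t=0}$ is a based cube satisfying the hypotheses of Theorem 4.4. It is therefore homotopy equivalent to $\widetilde C(D)$.*

*Proof.* *Vertices.* By Lemma 5.4(b), the differential of $\mathcal C_v$ is independent of $t$ and is defined over $\mathbb F[\Pi_v]$. Over that ring its cohomology is $\mathbb F$, by (H2). Let $\mathbf e_v$ be the nonzero class. It is homogeneous, and it freely generates the cohomology at $t=0$ over $R_v$.

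*One-dimensional faces.* Let $\Pi_-\subset\Pi_+$ be the lattices at the two ends. By Lemma 5.4(b) the total complex of the face is independent of $t$. By Proposition 5.5 it computes the twisted Floer cohomology of an unlink diagram with one crossing. Lemma 5.3 gives the lattice $\Pi_-$ for this diagram. So by (H2) the total cohomology is $R_-$, which has no $(A+1)$-torsion.

For a split, the cokernel of $R_-\to R_+$ embeds in the total cohomology and must vanish. Hence $|\mathbf e_{v'}|=|\mathbf e_v|+1$ and $\nu\neq0$. For a merge, the map $R_+\to R_-$ on cohomology is zero, and the resulting extension cannot split. Hence $|\mathbf e_{v'}|=|\mathbf e_v|$ and $\nu\neq0$.

These relations say that $|\mathbf e_v|-\delta_v$ is constant, so the cube is based. Moreover the face and its two generators are defined over $\mathbb F[\Pi_+]$, whose image in $R_+$ is $\mathbb F$. Therefore $\nu=1$.

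*Torus faces.* After inverting $A+1$ and $B+1$, the connecting map is a degree one map $R'_v[t]\,\mathbf e_v\to R'_v[t]\,\mathbf e_{v'}$. Since $\delta_{v'}=\delta_v+1$, its coefficient $\phi$ does not involve $t$. We may thus compute it at $t=1$.

By Proposition 5.5 the face computes the twisted Floer cohomology of an unlink diagram with two crossings. The conditions of Lemma 5.3 on the four segments are $n_2=n_4$ and $n_1+n_3=2n_2$. The lattice is therefore generated by $\Pi_v$ and the class of $w_1/w_3=A/B$. By (H2) the localized total cohomology is $R'_v/(A+B)$. It is also an extension of $\ker\phi$ by $\operatorname{coker}\phi$. It follows that $\phi\neq0$ and $(\phi)=(A+B)$. ∎

*Proof of Theorem 1.1.* Take the map $g$ of Theorem 4.4 for $\mathcal C|_{t=0}$ and set all $w_e=1$. The vertex differentials become zero on both sides, so the homotopy equivalences $g_{vv}$ become isomorphisms. We obtain an isomorphism of complexes
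$$g:CF_0(L_\alpha,X)\xrightarrow{\ \cong\ }(C(D),d).\tag{9}$$
It preserves the relative grading, and both it and its inverse respect the partial order on the cube. By Proposition 5.5, $X$ is quasi-isomorphic to $L_{(\infty,\dots,\infty)}$. By (5), the left side of (9) therefore computes $Kh_{symp,inv}(K)$. ∎

*Proof of Theorem 1.2.* Extend (9) linearly over $\mathbb F[t]$ and use it to transport the differential of $CF(L_\alpha,X)$. The result is a differential $d+\sum_{m\geq1}t^md^{(m)}$ on $C(D)[t]$, in which $d^{(m)}$ has degree $2m+1$. At $t=1$ it computes $\widehat{HF}(\Sigma(K)\#S^1\times S^2)$, by Proposition 5.5 and (5).

By Lemma 5.4(b), the terms divisible by $t$ vanish on faces of genus zero. Every subface of such a face has genus zero, so conjugation by $g$ preserves this property. ∎

*Proof of Corollary 1.3.* Filter the complex of Theorem 1.2 by degree. The first nonzero differential is $d$, which gives the spectral sequence and the inequality. The statement about equality follows from Theorem 1.1. ∎

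**Corollary 5.7.** *There is a spectral sequence from $Kh(K;\mathbb F)$ to $Kh_{symp,inv}(K)$ whose $r$th differential has bidegree $(r,2r-2)$. For quasi-alternating links, the second spectral sequence in (1) collapses.*

*Proof.* The first claim follows from Theorem 1.1, using Szabó's spectral sequence. For a quasi-alternating link, $\dim Kh(K;\mathbb F)=2\det K$ by [MO]. Hence all the inequalities
$$2\det K\leq2\dim\widehat{HF}(\Sigma(K))\leq\dim Kh_{symp,inv}(K)\leq\dim Kh(K;\mathbb F)$$
are equalities. ∎

## References

[AS] M. Abouzaid and I. Smith, *Khovanov homology from Floer cohomology*, J. Amer. Math. Soc. 32 (2019).

[BL] J. Baldwin and A. Levine, *A combinatorial spanning tree model for knot Floer homology*, Adv. Math. 231 (2012).

[HLS] K. Hendricks, R. Lipshitz and S. Sarkar, *A flexible construction of equivariant Floer homology and applications*, J. Topol. 9 (2016); correction, J. Topol. 13 (2020).

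[Kh] M. Khovanov, *A categorification of the Jones polynomial*, Duke Math. J. 101 (2000).

[KK] D. Kriz and I. Kriz, *A spanning tree cohomology theory for links*, Adv. Math. 255 (2014).

[Ma] C. Manolescu, *Nilpotent slices, Hilbert schemes, and the Jones polynomial*, Duke Math. J. 132 (2006).

[Mat] H. Matsumura, *Commutative Ring Theory*, Cambridge University Press, 1986.

[MO] C. Manolescu and P. Ozsváth, *On the Khovanov and knot Floer homologies of quasi-alternating links*, Proceedings of the Gökova Geometry-Topology Conference 2007.

[OS1] P. Ozsváth and Z. Szabó, *Holomorphic disks and topological invariants for closed three-manifolds*, Ann. of Math. 159 (2004).

[OS2] P. Ozsváth and Z. Szabó, *Holomorphic disks and three-manifold invariants: properties and applications*, Ann. of Math. 159 (2004).

[OS3] P. Ozsváth and Z. Szabó, *On the Heegaard Floer homology of branched double-covers*, Adv. Math. 194 (2005).

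[P] T. Perutz, *Hamiltonian handleslides for Heegaard Floer homology*, Proceedings of the Gökova Geometry-Topology Conference 2007.

[Re] R. Rezazadegan, *Pseudoholomorphic quilts and Khovanov homology*, arXiv:0912.0669.

[Ro] L. Roberts, *Totally twisted Khovanov homology*, Geom. Topol. 19 (2015).

[Sa] A. Saltz, *The Ozsváth–Szabó spectral sequence and combinatorial link homology*, arXiv:1510.02819.

[Se] C. Seed, *Computations of Szabó's geometric spectral sequence in Khovanov homology*, arXiv:1110.0735.

[Sei] P. Seidel, *Fukaya Categories and Picard–Lefschetz Theory*, European Mathematical Society, 2008.

[SS1] P. Seidel and I. Smith, *A link invariant from the symplectic geometry of nilpotent slices*, Duke Math. J. 134 (2006).

[SS2] P. Seidel and I. Smith, *Localization for involutions in Floer cohomology*, Geom. Funct. Anal. 20 (2010).

[SSS] S. Sarkar, C. Seed and Z. Szabó, *A perturbation of the geometric spectral sequence in Khovanov homology*, Quantum Topol. 8 (2017).

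[Sz] Z. Szabó, *A geometric spectral sequence in Khovanov homology*, J. Topol. 8 (2015).

[T1] E. Tweedy, *On the anti-diagonal filtration for the Heegaard Floer chain complex of a branched double-cover*, arXiv:1004.2476.

[T2] E. Tweedy, *The anti-diagonal filtration: reduced theory and applications*, arXiv:1109.3425.
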